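\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Gr}{\operatorname{Gr}}

\begin{document}

\title[Smooth subvarieties and real-rooted multidegrees]{Smooth subvarieties of small codimension\\ and real-rooted multidegrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Hartshorne conjectured in 1974 that a smooth subvariety of $\PP^n$ of dimension greater than $2n/3$ is a complete intersection \cite{Hartshorne}. This is known when $n$ is large compared with the degree \cite{BV,BEL,ESS}. Without a bound on the degree it is, to our knowledge, open in every codimension $c\ge2$, however large $n$ may be.

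A homology class of $\PP^n$ is a single integer and carries no trace of the conjecture. Products are different. Let $H_1,H_2$ be the hyperplane classes of $\PP^n\times\PP^m$, and let $1\le c<n,m$. A class of codimension $c$ has the form
\[
\xi=\sum_{i=0}^c e_i\,H_1^{c-i}H_2^{i}.
\]
We call the sequence $e_0,\ldots,e_c$ \emph{log-concave} if $e_i^2\ge e_{i-1}e_{i+1}$ for $0<i<c$, and \emph{real-rooted} if all roots of $\sum_i e_iT^i$ are real. A complete intersection has a real-rooted sequence. Huh proved that a nonzero integral class $\xi$ has a positive multiple represented by an irreducible subvariety exactly when the $e_i$ are nonnegative and log-concave, with no zero between two nonzero terms \cite{Huh}. From this he deduced the log-concavity of the coefficients of chromatic polynomials. The realization problem for irreducible subvarieties has since been studied in products of several projective spaces \cite{HHMWW,HuhVolume}. Huh's construction pays no attention to singularities, and we ask what happens if they are forbidden.

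\begin{question}
Which classes are represented, up to a positive multiple, by smooth subvarieties?
\end{question}

Problems of this kind go back to Borel and Haefliger \cite{BorelHaefliger}; compare \cite[Question 1.3]{Hartshorne}. We answer the question, up to taking limits, when the codimension is fixed and the ambient space is large. For two projective spaces, smoothness replaces log-concavity by real-rootedness. All varieties in this paper are complex and irreducible.

\begin{theorem}\label{intro}
Let $e_0,\ldots,e_c$ be nonnegative real numbers, not all zero. The following are equivalent.
\begin{enumerate}
\item For every $n>c$, the class $\sum_i e_iH_1^{c-i}H_2^i$ is a limit of positive multiples of classes of smooth subvarieties of $\PP^n\times\PP^n$.
\item The sequence $e_0,\ldots,e_c$ is real-rooted.
\end{enumerate}
\end{theorem}

This is a case of Theorem \ref{A}, which applies to any product of large projective spaces and large Grassmannians. It says that the class of a smooth subvariety of codimension $c$ is a product of $c$ nef real divisor classes, up to a relative error that tends to zero as the ambient space grows. \emph{The error does not depend on the degree of the subvariety.} Thus the numerical form of Hartshorne's conjecture holds asymptotically in these spaces. We mention four consequences of the theorem and its proof.
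\begin{enumerate}
\item Multidegrees of smooth subvarieties of $\PP^n\times\PP^m$ satisfy Newton's inequalities up to a factor tending to $1$ (Corollary \ref{Newton}).
\item In a large Grassmannian, the classes of all smooth subvarieties of codimension $c$ lie near a single ray, the ray of complete intersections (Corollary \ref{Grass}).
\item If a class is not a product of nef divisor classes, then every subvariety representing a multiple of it is singular in bounded codimension (Corollary \ref{singular}).
\item In $\PP^n$ itself, the degree of a smooth subvariety of small codimension is asymptotic to the product of the Harder--Narasimhan slopes of its normal bundle (Theorem \ref{C}).
\end{enumerate}
The second statement may be compared with the results of Hartshorne--Rees--Thomas, Hong, and Coskun on particular Schubert classes that cannot be smoothed \cite{HRT,Hong,Coskun}. At the opposite extreme, Koll\'ar and Voisin show that every cycle below the middle dimension is rationally equivalent to an integral combination of smooth subvarieties \cite{KV}.

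Our results are asymptotic. They do not show that any subvariety is a complete intersection, and the proof gives no explicit bound on how large the ambient space must be.

The proof concerns the Chern roots of the normal bundle $N$. By Sommese's version of Barth's theorem \cite{Barth,Sommese}, the Chern classes of $N$ are polynomials in the ambient classes, and we may evaluate them at positive points. Positivity of Schur classes then pushes the Chern roots toward the real axis. This is not enough: the roots $H_1+H_2\pm\sqrt{H_1H_2}$ are real at every positive point, but their product $H_1^2+H_1H_2+H_2^2$ has no real linear factor. We show that the roots are asymptotically \emph{linear}, by identifying them with Harder--Narasimhan slopes. Lemma \ref{key} bounds the degree of every quotient sheaf of $N$ from below by a sum of Chern roots, and Bogomolov's inequality forces equality for the Harder--Narasimhan quotients. Since the roots can have very different orders of magnitude, the argument is carried out one order at a time.

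The use of positivity to restrict the Chern roots of bundles of small rank on $\PP^n$ is an old idea, and so is the use of instability. For codimension two, see Ran \cite{Ran}, Holme--Schneider \cite{HS}, and Ellia--Franco \cite{EF}. These are the closest earlier arguments that we know.

\section{Preliminaries}

\subsection{Stable cohomology}

Fix integers $r\ge1$ and $0\le r_0\le r$. All constants below may depend on them. An \emph{ambient variety} is a product $X=X_1\times\cdots\times X_r$, where $X_i=\PP^{n_i}$ for $i\le r_0$, and where $X_i=\Gr(m_i,n_i)$ is the Grassmannian of $m_i$-dimensional subspaces of $\mathbb{C}^{m_i+n_i}$ for $i>r_0$. Its \emph{size} $|X|$ is the smallest of all the numbers $m_i$ and $n_i$.

Let $R=R_1\otimes\cdots\otimes R_r$. Here $R_i=\RR[H_i]$ for $i\le r_0$, and $R_i$ is the ring of symmetric functions over $\RR$ for $i>r_0$, in which case $H_i$ denotes the first power sum. The graded ring $R=\bigoplus_jR^j$ is a domain. It has a basis $\{\sigma_\lambda\}$ consisting of products of powers of the $H_i$ for $i\le r_0$ and Schur functions for $i>r_0$. The ring homomorphism $R\to H^*(X,\RR)$ taking these elements to Schubert classes gives isomorphisms
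\[
R^j\simeq H^{2j}(X,\RR)\qquad\text{for } j\le|X|.
\]
Write $\|\gamma\|$ for the sum of the absolute values of the coefficients of $\gamma$ in this basis, and $R^j_+$ for the cone of elements of $R^j$ with nonnegative coefficients. Classes of effective cycles lie in $R^j_+$, and $R^1_+$ is the nef cone.

A \emph{rescaling} is an automorphism $t$ of $R$ that multiplies $R_i^j$ by $t_i^j$, for some positive numbers $t_1,\ldots,t_r$.

Suppose that the fibers of the morphism from $\PP(T_X)$ defined by the global vector fields have dimension at most $a$. Sommese's theorem \cite{Sommese} states that $\pi_j(X,Z)=0$ for $j\le\dim X-a-2b+1$ and every smooth subvariety $Z$ of codimension $b$. For $\PP^n$ one can take $\dim X-a=n$, for $\Gr(m,n)$ one can take $\dim X-a=m+n-1$, and for a product one takes the minimum over the factors. We use the following consequence.

\begin{theorem}[Sommese]\label{Sommese}
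If $Z$ is a smooth subvariety of codimension $b$ in an ambient variety $X$, then the restriction $H^j(X,\RR)\to H^j(Z,\RR)$ is an isomorphism for $j\le|X|-2b$.
\end{theorem}

\subsection{Positive specializations}

A \emph{specialization with parameter} $s\in\RR_{>0}^r$ is an algebra homomorphism $\varphi:R\to\RR$ of the following form. We set $\varphi(H_i)=s_i$ for all $i$. For each $i>r_0$ we choose finitely many nonnegative numbers $\alpha_a,\beta_a$ with total sum less than $1$, and send the power sums of $R_i$ to
\[
\varphi(p_j)=s_i^j\Big(\sum_a\alpha_a^j-\sum_a(-\beta_a)^j\Big),\qquad j\ge2.
\]
These are specializations of Thoma \cite{Thoma}. We write $\varphi_s$ for the one in which all $\alpha_a$ and $\beta_a$ vanish. It sends the Schur function of a partition $\lambda$ of $j$ in $R_i$ to $s_i^jf^\lambda/j!$, where $f^\lambda$ is the number of standard tableaux of shape $\lambda$. If there are no Grassmannian factors, a specialization is simply evaluation at the point $s$.

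\begin{lemma}\label{spec}
Let $U\subseteq\RR_{>0}^r$ be a nonempty open set.
\begin{enumerate}
\item Every specialization is positive on every $\sigma_\lambda$.
\item An element of $R$ killed by all specializations with parameter in $U$ is zero.
\item Let $\Delta\in R^2$. Suppose that $\varphi_s(\Delta)=0$ for all $s\in U$, and that $\varphi(\Delta)\ge0$ for all $\varphi$ with parameter in $U$. Then $\Delta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coproduct formula for Schur functions \cite[I.5]{Macdonald} expresses the value of a Schur function in $R_i$ as a sum of nonnegative terms. One of them is $(s_i\theta)^jf^\lambda/j!$, with $\theta=1-\sum\alpha_a-\sum\beta_a>0$. This gives (1).

The ring $R$ is a polynomial ring in the $H_i$ and the power sums $p_j$, $j\ge2$, of the Grassmannian factors. The values of any finite set of these generators fill a set with nonempty interior, which gives (2).

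In (3), the first hypothesis says that $\Delta$ is a linear combination of the elements $p_2$ of the Grassmannian factors. Their values take both signs independently, so the second hypothesis gives $\Delta=0$.
\end{proof}

\subsection{Positivity and stability}

We recall three classical results. For the first, see \cite[Example 12.1.7]{Fulton}.

\begin{theorem}\label{Schur}
A Schur polynomial in the Chern classes of a globally generated vector bundle, capped with an effective cycle, is represented by an effective cycle, possibly zero.
\end{theorem}

\begin{theorem}[Aissen--Schoenberg--Whitney \cite{ASW}]\label{ASW}
Let $a_0,\ldots,a_c$ be real numbers, not all zero, and set $a_j=0$ for all other integers $j$. If every minor of the matrix $(a_{j-i})$ is nonnegative, then all roots of $\sum_j(-1)^ja_jT^{c-j}$ are real and nonnegative.
\end{theorem}

Let $A$ be an ample class on a smooth projective variety $Y$ of dimension $D\ge2$. We normalize the slope of a torsion-free sheaf $F$ as $c_1(F)A^{D-1}/(\operatorname{rk}F\cdot A^D)$. The \emph{Harder--Narasimhan slopes} of $F$ are the slopes of the factors of its Harder--Narasimhan filtration, each repeated as many times as the rank of the factor. The quotients of $F$ by the terms of this filtration are its \emph{Harder--Narasimhan quotients}.

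\begin{theorem}[Bogomolov]\label{Bog}
If $\mu_1,\ldots,\mu_k$ are the Harder--Narasimhan slopes of $F$, then
\[
\big(c_1(F)^2-2c_2(F)\big)A^{D-2}/A^D\ \le\ \mu_1^2+\cdots+\mu_k^2.
\]
\end{theorem}

Indeed, the left side is additive in exact sequences. For a semistable sheaf the statement follows from Bogomolov's inequality \cite[Theorem 7.3.1]{HL} and the Hodge index theorem.

We will combine this with an elementary inequality in the opposite direction.

\begin{lemma}\label{major}
Let $\rho_1,\ldots,\rho_k$ and $\mu_1\ge\cdots\ge\mu_k$ be real numbers with the same sum. Suppose that $\sum_{i>a}\rho_i\le\sum_{i>a}\mu_i$ whenever $\mu_a>\mu_{a+1}$. Then
\[
\sum_i\rho_i^2\ \ge\ \sum_i\mu_i^2+\sum_i(\rho_i-\mu_i)^2.
\]
\end{lemma}

\begin{proof}
The difference of the two sides is
\[
2\sum_i\mu_i(\rho_i-\mu_i)=2\sum_{a<k}(\mu_a-\mu_{a+1})\sum_{i\le a}(\rho_i-\mu_i)\ge0.\qedhere
\]
\end{proof}

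\section{The main results}

\subsection{Classes of smooth subvarieties}

We say that an element of $R^c$ \emph{splits} if it is a product of $c$ elements of $R^1_+$. The split elements form a closed cone.

\begin{theorem}\label{A}
For every $c\ge1$ and $\epsilon>0$ there is an integer $n_0$ with the following property. Let $Z$ be a smooth subvariety of codimension $c$ in an ambient variety of size at least $n_0$, and let $t$ be any rescaling. Then there are $L_1,\ldots,L_c\in R^1_+$ such that
\[
\big\|\,t[Z]-L_1\cdots L_c\,\big\|\le\epsilon\,\big\|\,t[Z]\,\big\|.
\]
\end{theorem}

No smaller closed cone would do. By Bertini's theorem, every split class is a limit of positive multiples of classes of smooth complete intersections, in every ambient variety of size greater than $c$.

The theorem also restricts the singularities of arbitrary subvarieties.

\begin{corollary}\label{singular}
Suppose that $\xi\in R^c_+$ does not split. Then there is an integer $n_1$ such that, in every ambient variety $X$ of size at least $n_1$, every subvariety whose class is a positive multiple of $\xi$ has a nonempty singular locus of codimension at most $n_1$ in $X$.
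\end{corollary}

\begin{proof}
Choose $\epsilon$ smaller than the distance from $\xi/\|\xi\|$ to the split cone, and choose $n_0\ge2c$ as in Theorem \ref{A}. Let $X_0$ be the ambient variety with all $m_i$ and $n_i$ equal to $n_0$, and let $n_1=\dim X_0$. Embed $X_0$ in $X$ in the standard way.

Suppose that $Z\subset X$ violates the conclusion. By Kleiman's transversality theorem \cite{Kleiman}, a general translate of $Z$ meets $X_0$ in a smooth scheme of pure codimension $c$ whose class is a positive multiple of $\xi$. This scheme is connected, since two disjoint components would give two nonzero elements of $R^c$ with product zero. This contradicts Theorem \ref{A}.
\end{proof}

\begin{example}
The class $H_1H_2+H_2H_3+H_3H_1$ is represented in $\PP^n\times\PP^n\times\PP^n$ by the cone over the small diagonal of $\PP^1\times\PP^1\times\PP^1$. It is a quadratic form of rank three, so it does not split. For large $n$, no multiple of it is the class of a smooth subvariety.
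\end{example}

\subsection{Products of two projective spaces}

A nonzero binary form with nonnegative coefficients splits if and only if its sequence of coefficients is real-rooted. Theorem \ref{intro} therefore follows from Theorem \ref{A} and the remark after it. Uniformity in the rescaling gives a statement about individual coefficients, however unequal their sizes.

\begin{corollary}\label{Newton}
For every $c\ge2$ and $0<\epsilon<1$ there is an $n_0$ such that, for $n,m\ge n_0$, the class $\sum_ie_iH_1^{c-i}H_2^i$ of any smooth subvariety of codimension $c$ in $\PP^n\times\PP^m$ satisfies
\[
e_i^2\ \ge\ (1-\epsilon)\Big(1+\frac1i\Big)\Big(1+\frac1{c-i}\Big)e_{i-1}e_{i+1}\qquad\text{for } 0<i<c.
\]
\end{corollary}

\begin{proof}
Take a sequence of counterexamples with $n,m\to\infty$ and the same index $i$. Then $e_{i-1}$ and $e_{i+1}$ are positive, and after a rescaling they are equal. By Huh's theorem, $e_i$ is now the largest coefficient. Divide by $e_i$ and pass to a convergent subsequence. The limit is real-rooted by Theorem \ref{A}, but it violates Newton's inequality, which is the displayed inequality with $\epsilon=0$.
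\end{proof}

\begin{example}
In codimension two, irreducible subvarieties satisfy $e_1^2\ge e_0e_2$, and smooth ones satisfy $e_1^2\ge(4-o(1))e_0e_2$. The condition
\[
\operatorname{rank}\begin{pmatrix}x_0&x_1&x_2\\y_0&y_1&y_2\end{pmatrix}\le1
\]
defines a subvariety of $\PP^n\times\PP^m$ with class $H_1^2+H_1H_2+H_2^2$. It is smooth if $n=2$, whatever $m$ may be. Hence both factors must be large in Theorem \ref{A}. If $n,m\ge3$, the subvariety is singular in codimension $6$ in $\PP^n\times\PP^m$, in agreement with Corollary \ref{singular}.
\end{example}

\begin{example}
The chromatic polynomial of the $4$-cycle is $q(q-1)(q^2-3q+3)$. In \cite{Huh} the sequence $1,3,3$ appears as the multidegree of the graph of a gradient map, a surface in $\PP^2\times\PP^2$. Cones over this surface have the same multidegree in every larger product. Since $3^2<4\cdot1\cdot3$, no multiple of this class is represented by a smooth subvariety once both factors are large.
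\end{example}

\subsection{Grassmannians}

On a single Grassmannian, the split classes are the nonnegative multiples of $H_1^c=\sum_\lambda f^\lambda\sigma_\lambda$. Theorem \ref{A} then reads as follows.

\begin{corollary}\label{Grass}
For every $c\ge1$ and $\epsilon>0$ there is an $n_0$ such that, for $m,n\ge n_0$, the class $\sum_\lambda a_\lambda\sigma_\lambda$ of any smooth subvariety of codimension $c$ in $\Gr(m,n)$ satisfies
\[
\frac{a_\lambda}{f^\lambda}\le(1+\epsilon)\frac{a_{\lambda'}}{f^{\lambda'}}\qquad\text{for any two partitions $\lambda$ and $\lambda'$ of $c$}.
\]
\end{corollary}

In particular, every Schubert class of codimension $c$ occurs in $[Z]$. Both $m$ and $n$ must be large, because $\Gr(m,n-1)$ is a smooth Schubert variety of codimension $m$ in $\Gr(m,n)$.

\subsection{Vector bundles of small rank}

The same argument shows that globally generated bundles of small rank have, asymptotically, the Chern classes of sums of line bundles.

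\begin{theorem}\label{B}
For every $c\ge1$ and $\epsilon>0$ there is an $n_0$ with the following property. For any globally generated vector bundle $E$ of rank $c$ on an ambient variety of size at least $n_0$, there are $L_1,\ldots,L_c\in R^1_+$ such that
\[
\Big\|\,c_j(E)-\sum_{i_1<\cdots<i_j}L_{i_1}\cdots L_{i_j}\Big\|\le\epsilon\,\|c_1(E)\|^j\qquad\text{for } 1\le j\le c.
\]
\end{theorem}

For a smooth complete intersection in $\PP^n$, the Harder--Narasimhan slopes of the normal bundle with respect to the hyperplane class are the degrees of the equations. Their product is the degree of the variety. Asymptotically this remains true for every smooth subvariety.

\begin{theorem}\label{C}
For every $c\ge1$ and $\epsilon>0$ there is an $n_0$ with the following property. If $Z\subset\PP^n$ is smooth of codimension $c$, with $n\ge n_0$, and if $\mu_1,\ldots,\mu_c$ are the Harder--Narasimhan slopes of its normal bundle, then
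\[
(1-\epsilon)\,\mu_1\cdots\mu_c\le\deg Z\le(1+\epsilon)\,\mu_1\cdots\mu_c.
\]
\end{theorem}

\section{Chern roots and quotient sheaves}

\subsection{The setting}

For the rest of the paper we consider a sequence, indexed by $\nu$, of the following data:
\begin{itemize}
\item an ambient variety $X$, with $|X|\to\infty$, and a rescaling $t$;
\item a smooth subvariety $Z\subseteq X$ of fixed codimension $b\ge0$ and of dimension $D$;
\item a globally generated vector bundle $E$ on $Z$ of fixed rank $c\ge1$.
\end{itemize}
We omit $\nu$ from the notation. Limits are taken as $\nu\to\infty$, and we pass to subsequences freely.

For each fixed $j$ and all large $\nu$, Theorem \ref{Sommese} identifies $H^{2j}(Z,\RR)$ and $H^{2j}(X,\RR)$ with $R^j$. We always compose these identifications with $t$. They remain compatible with products. If $\xi\in R^b_+$ denotes the class of $Z$, then pushforward from $Z$ to $X$ is multiplication by $\xi$.

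Call $\gamma\in R^j$ \emph{nonnegative} if $\gamma\xi\in R_+^{j+b}$. The class of an effective cycle on $Z$ is nonnegative.

\begin{lemma}\label{norm}
For each specialization $\varphi$ and each $j$ there is a constant $C$, independent of $\nu$, such that $\|\gamma\|\le C\varphi(\gamma)$ for every nonnegative $\gamma\in R^j$.
\end{lemma}

\begin{proof}
Since $R$ is a domain, compactness of the unit spheres of $R^j$ and $R^b$ gives $\|\gamma\|\|\xi\|\le C_1\|\gamma\xi\|$. By Lemma \ref{spec}(1), $\varphi$ is comparable to the norm on $R_+^{j+b}$ and on $R_+^b$. Hence $\|\gamma\|\|\xi\|\le C_2\varphi(\gamma)\varphi(\xi)$ and $0<\varphi(\xi)\le C_3\|\xi\|$.
\end{proof}

\begin{lemma}\label{polarization}
For each $s\in\RR_{>0}^r$ there are rational ample classes $M$ on $Z$ such that, for $j=1,2$ and uniformly in $\gamma\in R^j$,
\[
\gamma\cdot M^{D-j}/M^D=\varphi_s(\gamma)+o(\|\gamma\|).
\]
\end{lemma}

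\begin{proof}
Write $d_i=\dim X_i$, $d=\dim X$, and $(d)_j=d(d-1)\cdots(d-j+1)$. Let $h_i$ be the ample generator of the Picard group of $X_i$. For a partition $\lambda$ of $j$, the Schubert class $\sigma_\lambda$ of $X_i=\Gr(m,n)$ satisfies
\[
(d_i)_j\,\frac{\sigma_\lambda\cdot h_i^{d_i-j}}{h_i^{d_i}}=\frac{f^\lambda}{j!}\prod_{(a,a')\in\lambda}(m+a'-a)(n-a'+a)=(1+o(1))\,d_i^{\,j}\,\frac{f^\lambda}{j!}.
\]
The first equality comes from the hook length formula for the rectangle and for the complement of $\lambda$ in it. For a projective space and the class $h_i^j$, the left side is $(d_i)_j=(1+o(1))d_i^{\,j}$.

Take $M=\sum_ia_ih_i$, with rational numbers $a_i=(1+o(1))\,d_i/(d\,s_it_i)$. Expand the powers of $M$ by the multinomial theorem. For each fixed basis element $\sigma_\lambda\in R^j$, viewed as a class on $X$ through the rescaled identification, we obtain
\[
\sigma_\lambda\cdot M^{d-j}/M^d=(1+o(1))\,\varphi_s(\sigma_\lambda).
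\]
It follows that, on $X$, for $j=0,1,2$ and $\gamma\in R^j$,
\[
\gamma\,\xi\cdot M^{D-j}/M^d=\varphi_s(\gamma)\varphi_s(\xi)+o(\|\gamma\|\|\xi\|).
\]
Divide by the case $j=0$, $\gamma=1$, and use that $\varphi_s(\xi)$ is comparable to $\|\xi\|$.
\end{proof}

\subsection{Quotients}

By a \emph{quotient} we mean a torsion-free quotient sheaf $Q$ of $E$. Its determinant has a nonzero section, so $c_1(Q)$ is nonnegative.

Let $m$ be the rank of $Q$. Resolve the rational section of the Grassmann bundle of $E$ defined by $Q$. This gives a birational morphism $\pi:Y\to Z$, with $Y$ smooth and projective, and a locally free quotient $\widetilde Q$ of $\pi^*E$ that agrees generically with $Q$. The bundle $\widetilde Q$ is globally generated. The map $\bigwedge^mE\to\det Q$ is surjective in codimension one, so
\[
c_1(\widetilde Q)=\pi^*c_1(Q)-[G]
\]
for an effective exceptional divisor $G$.

Give the variable $z_i$ degree $i$. For a homogeneous $\Phi\in\RR[z_1,\ldots,z_m]$ of degree $j$, put
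\[
\Phi(Q)=\pi_*\Phi\big(c_1(\widetilde Q),\ldots,c_m(\widetilde Q)\big)\in R^j.
\]
In particular, $z_1(Q)=c_1(Q)$.

\begin{lemma}\label{moments}
Let $\Phi$ be a monomial of degree $j$. For large $\nu$, the class $\Phi(Q)$ is nonnegative, and $\varphi(\Phi(Q))\le\varphi(c_1(Q))^j$ for every specialization $\varphi$.
\end{lemma}

\begin{proof}
By Pieri's rule, $\Phi$ and $z_1^j-\Phi$ are nonnegative combinations of Schur polynomials. By Theorem \ref{Schur}, both give nonnegative classes. It remains to bound $\varphi(z_1^j(Q))$. The projection formula gives
\[
z_1^j(Q)=c_1(Q)\cdot z_1^{j-1}(Q)-\pi_*\big([G]\cdot c_1(\widetilde Q)^{j-1}\big),
\]
and the last pushforward is nonnegative. Apply $\varphi$ and use induction on $j$.
\end{proof}

\subsection{Chern roots at a given scale}

Let
\[
P(T)=\sum_{j=0}^c(-1)^jc_j(E)\,T^{c-j}\in R[T].
\]
A \emph{scale} is a sequence $w$ of positive numbers. Divide $P(wT)$ by the largest of the norms of its coefficients. Along a subsequence, the result converges to a nonzero polynomial
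\[
P_w(T)=\sum_{j=0}^c(-1)^jg_j\,T^{c-j},\qquad g_j\in R^j.
\]
Let $k$ be the degree of $P_w$. Informally, $k$ counts the Chern roots of size $O(w)$. By Lemma \ref{norm}, $\varphi(g_j)>0$ whenever $g_j\ne0$. So $\varphi(P_w)$ has degree $k$ for every specialization $\varphi$.

\begin{lemma}\label{real}
All roots of $\varphi(P_w)$ are real and nonnegative.
\end{lemma}

\begin{proof}
A minor of the matrix $\big(c_{j-i}(E)\big)$ is zero or a skew Schur polynomial in the Chern classes. By the Littlewood--Richardson rule and Theorem \ref{Schur}, each fixed minor is a nonnegative class for large $\nu$. Since the minor is homogeneous, its value under $\varphi$ stays nonnegative when each $c_j(E)$ is multiplied by $w^{c-j}$ and by a common positive number. Passing to the limit, all minors of $\big(\varphi(g_{j-i})\big)$ are nonnegative. Now apply Theorem \ref{ASW}.
\end{proof}

Denote these roots by $\rho_1(\varphi)\ge\cdots\ge\rho_k(\varphi)$. For $0\le m\le k$, let $\tau_m(\varphi)$ be the sum of the $m$ smallest of them.

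\begin{lemma}\label{key}
Let $Q$ be a sequence of quotients of rank $m$ with $c_1(Q)/w\to\ell\in R^1$, and let $\varphi$ be any specialization.
\begin{enumerate}
\item We have $m\le k$ and $\tau_m(\varphi)\le\varphi(\ell)$.
\item If $m=k$, then for every homogeneous $\Phi$ of degree $j$, the number $\varphi(\Phi(Q))/w^j$ converges to the value of $\Phi$ at the elementary symmetric functions of $\rho_1(\varphi),\ldots,\rho_k(\varphi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $m\ge1$. By Lemma \ref{moments} and a diagonal argument, there is a subsequence along which
\[
\psi(\Phi)=\lim\varphi(\Phi(Q))/w^{\deg\Phi}
\]
exists for every monomial $\Phi$. This defines a linear functional $\psi$ on $\RR[z_1,\ldots,z_m]$ with
\begin{equation}\label{growth}
\psi(1)=1,\qquad 0\le\psi(z_1^j)\le\varphi(\ell)^j\quad\text{for all } j\ge1.
\end{equation}

Let $q(T)=T^m-z_1T^{m-1}+\cdots+(-1)^mz_m$. For $0\le i<m$, let $u_{i,a}$ be the coefficient of $T^i$ in the remainder of $T^a$ on division by $q(T)$. It is a homogeneous polynomial of degree $a-i$ in $z_1,\ldots,z_m$. By the Whitney formula, $\pi^*P(T)$ is divisible by the polynomial obtained from $q(T)$ by substituting the Chern classes of $\widetilde Q$. Its remainder is therefore zero. Multiply the remainder by a monomial $\Phi$ in these Chern classes and push forward. We get
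\[
\sum_{j=0}^c(-1)^jc_j(E)\cdot(\Phi\,u_{i,c-j})(Q)=0.
\]
Apply $\varphi$, divide by $w^{\deg\Phi-i}$ and by the normalizing factor of $P(wT)$, and pass to the limit. This gives
\[
\psi\Big(\Phi\cdot\sum_{j=0}^c(-1)^j\varphi(g_j)\,u_{i,c-j}\Big)=0.
\]
So $\psi$ factors through the quotient $B$ of $\RR[z_1,\ldots,z_m]$ by the ideal generated by the coefficients of the remainder of $\varphi(P_w)$ on division by $q(T)$.

The complex points of $B$ are the monic divisors of degree $m$ of $\varphi(P_w)$. There are finitely many of them, so $B$ has finite dimension. Since $\psi(1)=1$, there is at least one, and hence $m\le k$.

Every eigenvalue of multiplication by $z_1$ on $B$ is a sum of $m$ roots of $\varphi(P_w)$. By Lemma \ref{real} it is real and at least $\tau_m(\varphi)$. Suppose that $\tau_m(\varphi)>\varphi(\ell)$. Then the sequence $\psi(z_1^j)$, $j\ge0$, is a finite sum $\sum_\theta f_\theta(j)\theta^j$, with polynomials $f_\theta$ and real numbers $\theta>\varphi(\ell)\ge0$. It is not identically zero, so it cannot satisfy \eqref{growth}. This proves (1).

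If $m=k$, the remainder is $\varphi(P_w)$ minus its leading coefficient times $q(T)$. Then $B=\RR$, and $\psi$ is evaluation at the elementary symmetric functions of the roots. This holds for every subsequential limit $\psi$, which proves (2).
\end{proof}

\section{Factorization of the Chern polynomial}

\subsection{Factorization at one scale}

We keep the notation of the previous section. An integer $m$ with $0<m<k$ is a \emph{gap} of $\varphi$ if $\rho_{k-m}(\varphi)>\rho_{k-m+1}(\varphi)$.

\begin{proposition}\label{onescale}
Let $w$ be a scale, and let $k=\deg P_w\ge1$. Suppose that there are quotients $Q$ of rank $k$ with $c_1(Q)/w\to\ell$. Then there are $L_1,\ldots,L_k\in R^1_+$ with sum $\ell$ such that
\[
P_w(T)=(-1)^{c-k}g_{c-k}\prod_{i=1}^k(T-L_i).
\]
Moreover, the $L_i$ can be ordered, and a parameter $s$ chosen, so that $\rho_i(\varphi_s)=\varphi_s(L_i)$ and so that the following holds along a subsequence: for every gap $m$ of $\varphi_s$ there are quotients $Q_m$ of rank $m$ with
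\[
c_1(Q_m)/w\longrightarrow L_{k-m+1}+\cdots+L_k.
\]
\end{proposition}

\begin{proof}
By Lemmas \ref{norm} and \ref{moments}, we may assume that $(z_1^2-2z_2)(Q)/w^2$ converges to some $\Theta\in R^2$; we read $z_2=0$ if $k=1$. Lemma \ref{key}(2) gives, for every specialization $\varphi$,
\begin{equation}\label{power}
\varphi(\ell)=\sum_i\rho_i(\varphi),\qquad\varphi(\Theta)=\sum_i\rho_i(\varphi)^2.
\end{equation}

\medskip
\noindent 1. \emph{For any parameter $s$ there is a subsequence along which, for every gap $m$ of $\varphi_s$, there are quotients $Q_m$ of rank $m$ with $c_1(Q_m)/w\to\ell_m$ and $\varphi_s(\ell_m)=\tau_m(\varphi_s)$.}

Let $M$ be as in Lemma \ref{polarization}, and let $\pi:Y\to Z$ and $\widetilde Q$ be attached to $Q$. Put $A=\pi^*M+\delta A_0$, where $A_0$ is ample on $Y$. For each $\nu$ we take the rational number $\delta>0$ so small that $A^D/M^D\to1$ and
\[
\frac{c_1(\widetilde Q)A^{D-1}}{w\,A^D}\to\varphi_s(\ell),\qquad
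\frac{\big(c_1(\widetilde Q)^2-2c_2(\widetilde Q)\big)A^{D-2}}{w^2A^D}\to\varphi_s(\Theta).
\]
This is possible by the projection formula and Lemma \ref{polarization}.

Consider the Harder--Narasimhan filtration of $\widetilde Q$ with respect to $A$. Its slopes are nonnegative because $\widetilde Q$ is globally generated, and their sum is $O(w)$. We may assume that the ranks in the filtration do not depend on $\nu$, and that the slopes divided by $w$ converge to numbers $\mu_1\ge\cdots\ge\mu_k$. By \eqref{power} and Theorem \ref{Bog},
\begin{equation}\label{upper}
\sum_i\rho_i(\varphi_s)=\sum_i\mu_i,\qquad\sum_i\rho_i(\varphi_s)^2\le\sum_i\mu_i^2.
\end{equation}

Let $F$ be a Harder--Narasimhan quotient of $\widetilde Q$, of rank $m$, and let $Q_m$ be the quotient of $E$ with the same generic fiber. Since $\pi$ is an isomorphism outside a subset of codimension two in $Z$, we have $\pi_*c_1(F)=c_1(Q_m)$. Since $c_1(F)$ is effective,
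\[
c_1(Q_m)\cdot M^{D-1}=c_1(F)\cdot(\pi^*M)^{D-1}\le c_1(F)\cdot A^{D-1}.
\]
By Lemmas \ref{norm} and \ref{polarization}, the left side divided by $M^D$ is $(1+o(1))\varphi_s(c_1(Q_m))$. Hence $c_1(Q_m)/w$ is bounded, and we may assume that it converges to some $\ell_m$. Together with Lemma \ref{key}(1), we obtain
\begin{equation}\label{sandwich}
\tau_m(\varphi_s)\le\varphi_s(\ell_m)\le\mu_{k-m+1}+\cdots+\mu_k.
\end{equation}

This applies to every $m$ with $\mu_{k-m}>\mu_{k-m+1}$. Lemma \ref{major} and \eqref{upper} now force $\mu_i=\rho_i(\varphi_s)$ for all $i$. Therefore every gap of $\varphi_s$ is the rank of a Harder--Narasimhan quotient, and equality holds throughout \eqref{sandwich}.

\medskip
\noindent 2. \emph{The roots are linear functions of the parameter on an open set.}

Fix $s$ such that $\varphi_s(P_w)$ has the largest possible number of distinct roots. By continuity of roots, $\varphi_{s'}$ has the same gaps as $\varphi_s$ for all $s'$ near $s$. Fix a subsequence, quotients $Q_m$, and limits $\ell_m$ as in step 1 for $s$. We claim that
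\begin{equation}\label{linear}
\tau_m(\varphi_{s'})=\varphi_{s'}(\ell_m)\qquad\text{for every gap $m$ and all $s'$ near $s$}.
\end{equation}

Put $\eta=\rho_{k-m}(\varphi_s)-\rho_{k-m+1}(\varphi_s)>0$. Take $s'$ so near to $s$ that
\[
\max_i(s_i/s_i')\cdot\tau_m(\varphi_{s'})<\tau_m(\varphi_s)+\eta.
\]
Step 1 for $s'$ provides, along a further subsequence, quotients $Q'_m$ with $c_1(Q'_m)/w\to\ell'_m$ and $\varphi_{s'}(\ell'_m)=\tau_m(\varphi_{s'})$. Every specialization is nonnegative on $\ell'_m$, so $\ell'_m\in R^1_+$. Consequently
\begin{equation}\label{close}
\varphi_s(\ell_m)+\varphi_s(\ell'_m)<2\tau_m(\varphi_s)+\eta.
\end{equation}

Suppose that $Q_m\ne Q_m'$ for infinitely many $\nu$. Let $S,S'\subset E$ be their kernels. Let $Q_+=E/(S\cap S')$, and let $Q_-$ be $E/(S+S')$ modulo torsion. We may assume that $Q_\pm$ has rank $m\pm a$, for a fixed $a\ge1$. The exact sequence
\[
0\longrightarrow S\cap S'\longrightarrow S\oplus S'\longrightarrow S+S'\longrightarrow0
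\]
shows that $c_1(Q_m)+c_1(Q'_m)-c_1(Q_+)-c_1(Q_-)$ is effective. In particular, the nonnegative classes $c_1(Q_\pm)/w$ are bounded, and we may assume that they converge. Lemma \ref{key}(1) gives $m+a\le k$ and
\[
\varphi_s(\ell_m)+\varphi_s(\ell'_m)\ge\tau_{m+a}(\varphi_s)+\tau_{m-a}(\varphi_s)\ge2\tau_m(\varphi_s)+a\eta.
\]
This contradicts \eqref{close}. So $Q_m=Q'_m$ for large $\nu$, hence $\ell_m=\ell'_m$, and \eqref{linear} follows.

Put $\ell_0=0$ and $\ell_k=\ell$. For consecutive members $m<m'$ of the set consisting of $0$, $k$, and the gaps, define
\[
L_i=\frac{\ell_{m'}-\ell_m}{m'-m}\qquad\text{for } k-m'<i\le k-m.
\]
By \eqref{power} and \eqref{linear}, there is an open neighborhood $U$ of $s$ such that
\begin{equation}\label{roots}
\rho_i(\varphi_{s'})=\varphi_{s'}(L_i)\qquad\text{for all $i$ and all } s'\in U.
\end{equation}

\medskip
\noindent 3. \emph{The factorization holds in $R[T]$.}

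Let $\varphi$ be any specialization with parameter $s'\in U$. It agrees with $\varphi_{s'}$ on $R^1$. So the sequence $\varphi(L_i)$ is nonincreasing, and it drops only at the gaps of $\varphi_s$. For each such gap $m$, Lemma \ref{key}(1) applied to $Q_m$ gives $\tau_m(\varphi)\le\varphi(\ell_m)$. Put $\Delta=\Theta-\sum_iL_i^2$. By \eqref{power} and Lemma \ref{major},
\[
\varphi(\Delta)\ge\sum_i\big(\rho_i(\varphi)-\varphi(L_i)\big)^2\ge0.
\]
By \eqref{roots}, $\varphi_{s'}(\Delta)=0$ for all $s'\in U$. Lemma \ref{spec}(3) gives $\Delta=0$. Hence $\rho_i(\varphi)=\varphi(L_i)$ for every $\varphi$ with parameter in $U$, and Lemma \ref{spec}(2) yields the factorization of $P_w$.

It follows that $\varphi(L_i)$ is a root of $\varphi(P_w)$ for every specialization $\varphi$. These roots are nonnegative, so $L_i\in R^1_+$. The last assertion of the proposition holds by the definition of the $L_i$.
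\end{proof}

\subsection{Proof of Theorem \ref{A}}

Suppose that the theorem fails for some $c$ and $\epsilon$. Then there is a sequence of data as in Section 4, with $b=c$, for which $\xi/\|\xi\|$ stays at distance at least $\epsilon$ from the split cone. Let $E$ be the normal bundle of $Z$. It is globally generated because $T_X$ is, and the self-intersection formula gives $c_c(E)=\xi\ne0$.

We first note that $c_1(Q)\ne0$ for every quotient $Q$ of rank $m\ge1$, once $\nu$ is large. Otherwise, Lemmas \ref{norm} and \ref{moments} give $\Phi(Q)=0$ for every monomial $\Phi$ of degree between $1$ and $c$. On the other hand, $\pi^*c_c(E)$ is the product of $c_m(\widetilde Q)$ and the top Chern class of the kernel of $\pi^*E\to\widetilde Q$. The latter is a polynomial in the Chern classes of $\pi^*E$ and $\widetilde Q$. Pushing forward would give $c_c(E)=0$.

Say that \emph{stage $k$ is reached} if, along a subsequence, the following two statements hold.
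\begin{enumerate}
\item[(a)] The class $c_{c-k}(E)$ is nonzero, and $c_{c-k}(E)/\|c_{c-k}(E)\|$ converges to a split element. For $k=c$ the limit is the empty product $1$.
\item[(b)] If $k>0$, there are quotients $Q$ of rank $k$ such that $\deg P_w=k$ for the scale $w=\|c_1(Q)\|$.
\end{enumerate}
Stage $c$ is reached with $Q=E$, since $\deg P_w\ge c$ by Lemma \ref{key}(1). We show that if stage $k>0$ is reached, then so is some stage $m<k$.

We may assume that $c_1(Q)/w$ converges to some $\ell\ne0$. Apply Proposition \ref{onescale}. An element of $R^1_+$ is zero exactly when $\varphi_s$ kills it. So there is an $m$ with $0\le m<k$ such that $L_1,\ldots,L_{k-m}$ are nonzero and the remaining $L_i$ are zero. Comparing coefficients of $T^m$, we find
\begin{equation}\label{step}
g_{c-m}=g_{c-k}\,L_1\cdots L_{k-m}\ne0.
\end{equation}
For every $j$, the element $g_j$ is a limit of positive multiples of $c_j(E)$. Hence (a) for $k$ implies (a) for $m$.

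If $m>0$, then $m$ is a gap of $\varphi_s$, and the proposition supplies quotients $Q_m$ of rank $m$ with
\[
0<w':=\|c_1(Q_m)\|=o(w).
\]
Since $g_{c-m}\ne0$, we have $\|c_j(E)\|\,w^{c-j}=O\big(\|c_{c-m}(E)\|\,w^m\big)$ for every $j$. Therefore
\[
\|c_j(E)\|\,(w')^{c-j}=o\big(\|c_{c-m}(E)\|\,(w')^m\big)\qquad\text{whenever } c-j>m.
\]
This says that $\deg P_{w'}\le m$. Lemma \ref{key}(1), applied to $Q_m$ at the scale $w'$, gives the reverse inequality. So (b) holds for $m$.

After at most $c$ steps, stage $0$ is reached. Then $\xi/\|\xi\|$ converges along a subsequence to a split element, a contradiction. \qed

\subsection{Proof of Theorem \ref{B}}

Take a sequence of counterexamples, with $Z=X$ and with $t$ the identity. If $c_1(E)=0$, all Chern classes of positive degree vanish by Lemmas \ref{norm} and \ref{moments}, and we can take all $L_i=0$. So $w=\|c_1(E)\|$ is a scale. Pass to a subsequence along which $c_1(E)/w$ converges. By Lemma \ref{key}(1) with $Q=E$, the polynomial $P_w$ has degree $c$. Proposition \ref{onescale} shows that $c_j(E)/w^j$ converges to the $j$-th elementary symmetric function of $L_1,\ldots,L_c$. The classes $wL_i$ then satisfy the conclusion of the theorem for large $\nu$, a contradiction. \qed

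\subsection{Proof of Theorem \ref{C}}

Take a sequence of counterexamples, with $t$ the identity and $E$ the normal bundle. Identify each $R^j$ with $\RR$ by setting $H_1=1$, so that $c_c(E)=\deg Z$. Order the slopes as $\mu_1\ge\cdots\ge\mu_c\ge0$, and let $v(a)$ be the sum of the $a$ smallest of them. The function $v$ is convex, and it is linear between consecutive ranks of Harder--Narasimhan quotients. Every quotient of rank $a$ has first Chern class at least $v(a)$, with equality for the Harder--Narasimhan quotients. We may assume that the ranks of these quotients do not depend on $\nu$.

Run the proof of Theorem \ref{A}, and consider the passage from stage $k$ to stage $m$, with its data $Q$, $w$, and $L_1\ge\cdots\ge L_k$. Write $\tau_a$ for the sum of the $a$ smallest $L_i$.

We have $v(k)\le c_1(Q)=w$. Let $k'$ be the smallest rank of a Harder--Narasimhan quotient with $k'\ge k$. The $k$-th through $k'$-th smallest slopes are equal, so $v(k')\le cw$. Lemma \ref{key}(1) therefore applies, along a subsequence, to all Harder--Narasimhan quotients of rank at most $k'$. It gives $k'=k$, and $\lim v(a)/w\ge\tau_a$ at their ranks $a$. Since $\tau$ is convex and $v$ is linear between these ranks, this inequality holds for all $a\le k$.

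Conversely, the quotients in Proposition \ref{onescale} give $\lim v(a)/w\le\tau_a$ when $a$ is $0$, $k$, or a gap. Since $v$ is convex and $\tau$ is linear between these values, this too holds for all $a\le k$. Hence $\mu_{c-k+i}/w\to L_i$ for $1\le i\le k$.

By \eqref{step}, the ratio $c_{c-m}(E)/\big(c_{c-k}(E)\,w^{k-m}\big)$ tends to $L_1\cdots L_{k-m}\ne0$. Therefore
\[
\frac{c_{c-m}(E)}{c_{c-k}(E)\,\mu_{c-k+1}\cdots\mu_{c-m}}\longrightarrow1.
\]
Multiplying over all stages gives $\deg Z/(\mu_1\cdots\mu_c)\to1$ along a subsequence, a contradiction. \qed

\end{document}
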